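# Rigid actions and trivial fundamental groups for all non-amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every countable non-amenable group has a free, mixing, rigid action by automorphisms of the infinite-dimensional torus. This solves Popa's problem of characterizing the groups that admit rigid actions. We deduce that every countable non-amenable group has continuum many free ergodic actions whose II₁ factors have trivial fundamental group, which proves a conjecture of Popa and Vaes. The outer automorphism group of their orbit equivalence relations can be any prescribed countable group.

## 1. Introduction

A probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is *rigid* if the inclusion $L^\infty(X)\subset L^\infty(X)\rtimes\Gamma$ has Popa's relative property (T) [P1]. The basic example is $SL_2(\mathbb Z)\curvearrowright\mathbb T^2$.

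Ioana [I] used this example to construct uncountably many orbit inequivalent actions of every group containing $\mathbb F_2$. Epstein [E] extended his result to all non-amenable groups, using the Gaboriau–Lyons theorem [GL]. Strong non-classification theorems followed [IKT, GaL]. These results do not give rigid actions of a general group, and they do not compute the symmetries of the actions they produce. To my knowledge, the following two questions have remained open.

**Problem** (Popa [P1, Problem 5.10.2]). Which countable groups have a free ergodic rigid action?

Such actions were known for certain linear groups [Bu, F, IS], including all finitely generated non-amenable linear groups in characteristic zero with trivial solvable radical [Bo]. They were also known for all non-amenable free products [G]. Even the case of $\mathbb F_2\times\mathbb Z$ was a question of Ioana and Shalom, answered in [Bo]. For a general non-amenable group, the best result was [I, Theorem 4.3], which gives a rigid *subalgebra* of $L^\infty(X)$ with relative commutant $L^\infty(X)$.

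**Conjecture** (Popa–Vaes [PV2, Introduction]). Every countable non-amenable group has a free ergodic pmp action whose II₁ factor $M$ has trivial fundamental group $\mathcal F(M)=\{t>0:M^t\cong M\}$.

This was known for special classes, such as $SL_2(\mathbb Z)$, ICC Kazhdan groups, and various direct and free products; see [P1, PV2, G] and their references. Orbit relations with trivial outer automorphism group were likewise known only for special classes, surveyed in [G].

We settle both questions.

**Theorem A.** *Every countable non-amenable group $\Gamma$ acts by continuous automorphisms on $X\cong\mathbb T^{\mathbb N}$ so that:*

1. *for Haar measure, the action is essentially free and mixing of all orders;*
2. *for $A=\widehat X\cong\bigoplus_{\mathbb N}\mathbb Z$, the pair $(A\rtimes\Gamma,A)$ has relative property (T). In particular, the action is rigid.*

*If $G$ is any countable group containing $\Gamma$, the action can be chosen to extend to an action of $G$ by automorphisms that satisfies (1).*

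Infinite amenable groups have no free ergodic rigid actions (see [I, Theorem 4.3]). So an infinite countable group has one if and only if it is non-amenable.

Ioana asked, after Proposition 4.5 of [I], whether a group acting on $\bigoplus_{\mathbb N}\mathbb Z$ with a weaker form of these properties must contain $\mathbb F_2$. There are non-amenable groups without free subgroups of rank two, so Theorem A shows that the answer is no.

**Theorem B.** *Every pmp action of a countable non-amenable group on a standard probability space is a quotient of a free rigid pmp action. If the given action is ergodic, weakly mixing or mixing, then so is the rigid one.*

That a rigid action can have a non-rigid quotient was shown in [IV].

**Theorem C.** *Let $\Gamma$ be a countable non-amenable group and $\Lambda$ any countable group. There are free ergodic pmp actions $\Gamma\curvearrowright Y_p$, $0<p<1/2$, whose orbit relations $\mathcal R_p$ and factors $M_p=L^\infty(Y_p)\rtimes\Gamma$ satisfy:*

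1. *if $M_p\cong M_{p'}^t$, then $p=p'$ and $t=1$. In particular, $\mathcal F(M_p)=\mathcal F(\mathcal R_p)=\{1\}$;*
2. *$\operatorname{Out}(\mathcal R_p)\cong\Lambda$;*
3. *every automorphism of $M_p$ preserves $L^\infty(Y_p)$ up to unitary conjugacy.*

**Method and credit.** The torus $X$ is an infinite error-correcting code. We put a polynomial at each point of $\mathbb N\times\Gamma$ and require neighbouring polynomials to share a value. A nonzero polynomial has few zeros, and this forces most generators of $\Gamma$ to expand any small element of $X$. Non-amenability is used only to show that this heavily overdetermined system has many solutions. The Gaboriau–Lyons theorem is not needed.

The code is modelled on those of Tanner [T] and Sipser–Spielman [SS]. The use of non-amenability to defeat a dimension count is inspired by Bartholdi [Ba]. The spectral measure argument follows Burger [Bu] and Shalom [Sh].

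Theorem C combines Theorem A with generalized Bernoulli shifts as in [PV1], taken over a subrelation as in [E]. Its proof uses the separability argument of [P1, I] and Popa's deformation/rigidity method [P2].

**Rigid inclusions.** An inclusion $Q\subset(M,\tau)$ is *rigid* if every asymptotically tracial and asymptotically $M$-central sequence of unit vectors in $M$-bimodules is at distance $o(1)$ from $Q$-central vectors. We use the following facts [P1, Section 4].

* **(R1)** Let $Q\subset M$ be rigid. If subunital, subtracial, normal completely positive maps on $M$ tend to the identity pointwise in $\|\cdot\|_2$, then they do so uniformly on the unit ball of $Q$.
* **(R2)** Rigidity persists when $M$ is enlarged. It also passes to $Qe\subset eMe$ for projections $e\in Q'\cap M$.

## 2. The torus

Fix countable groups $\Gamma\le G$ with $\Gamma$ non-amenable. Our convention is $0\in\mathbb N$.

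### 2.1. Definition

By Kesten's theorem, the averaging operator of some finite symmetric subset of $\Gamma$ has norm less than $1$ on $\ell^2(\Gamma)$, and hence on $\ell^2(G)$. List all words of a sufficiently large fixed length in this subset, each 16 times. We obtain $s_1,\dots,s_k\in\Gamma$, with repetitions allowed, such that:

* $16$ divides $k$;
* there is an involution $i\mapsto\bar\imath$ with $s_{\bar\imath}=s_i^{-1}$;
* the operator $f\mapsto\frac1k\sum_i f(\,\cdot\,s_i)$ has norm at most $1/160$ on $\ell^2(G)$.

Put $m=k/4$.

Choose a prime $q\ge 2k+1$ and a primitive $q$-th root of unity $\zeta$. Let $\mathcal O=\mathbb Z[\zeta]$. The difference of any two distinct elements among $(\zeta^j-1)/(\zeta-1)$, $0\le j<q$, is a unit of $\mathcal O$. Choose $2k+1$ of these elements and name them
$$\Sigma=\{a_1,\dots,a_k,\ b_1,\dots,b_k,\ c\}.$$

Let $K=\mathcal O\otimes_{\mathbb Z}\mathbb R/\mathbb Z\cong(\mathbb R/\mathbb Z)^{q-1}$, a compact $\mathcal O$-module. Let $\mathcal P\cong K^m$ be the group of formal polynomials of degree less than $m$ with coefficients in $K$. Each $f\in\mathcal P$ has a value $f(t)\in K$ at every $t\in\Sigma$. Vandermonde determinants of distinct points of $\Sigma$ are units, so:

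$$\text{evaluation at any $m$ distinct points of $\Sigma$ is an isomorphism }\mathcal P\to K^m.\tag{2.1}$$

On $K$ and $\mathcal P$, let $|\cdot|$ be the maximum, over all circle coordinates, of the distance to $0$ in $\mathbb R/\mathbb Z$. Continuous homomorphisms between finite-dimensional tori are Lipschitz. Apply this to the evaluation maps and to the inverses of the isomorphisms (2.1). We get $\kappa\ge1$ such that, for all $f\in\mathcal P$,

$$|f(t)|\le\kappa|f|\ \text{ for all }t\in\Sigma,\qquad |f(t)|<|f|/\kappa\ \text{ for fewer than $m$ points }t\in\Sigma.\tag{2.2}$$

Put $\varepsilon=1/(2\kappa^2)$ and choose an integer $D\ge\kappa\varepsilon^{-m}$. Choose elements $g_r\in G$ and homomorphisms $\ell_r:\mathcal P\to K$, for $r\ge1$, as follows.

* For $1\le r\le m$, let $g_r=e$, and let $\ell_r(f)$ be $D$ times the coefficient of $f$ in degree $r-1$.
* For $r>m$, let $(g_r,\ell_r)$ enumerate all pairs consisting of an element of $G$ and one of the $m$ coefficient maps.

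We call the elements of $V=\mathbb N\times G$ *vertices*. For $x\in\mathcal P^V$, consider the following equations, where $g$ ranges over $G$:

$$x(r+1,g)(a_i)=x(r,gs_i)(b_i)\qquad(r\ge0,\ 1\le i\le k),\tag{E}$$
$$x(r,g)(c)=\ell_r\big(x(0,gg_r)\big)\qquad(r\ge1),\tag{C}$$
$$x(0,g)(c)=0.\tag{Z}$$

Let $\widetilde X$ be the compact group of solutions of (E) and (C). Let $X\le\widetilde X$ be the subgroup on which (Z) also holds. The group $G$ acts on both by $(hx)(r,g)=x(r,h^{-1}g)$. The subgroup $X$ is the kernel of the equivariant homomorphism
$$\Pi:\widetilde X\to K^G,\qquad \Pi(x)(g)=x(0,g)(c).$$

### 2.2. Solving the equations

Call $w:G\to(0,\infty)$ *admissible* if it tends to $0$ at infinity and, for all $g\in G$ and $r\geq 1$,

$$\sum_{i=1}^k w(gs_i)\le\frac{k}{40}\,w(g),\qquad w(gg_r)\ge3^{-r}w(g).\tag{2.3}$$

Left translates and finite sums of admissible functions are admissible.

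**Lemma 2.1.** *An admissible function exists.*

*Proof.* Define a positivity-preserving operator on $\ell^2(G)$ by
$$(Lf)(g)=\frac{40}{k}\sum_i f(gs_i)+\sum_{r\ge1}3^{-r}f(gg_r^{-1}).$$
Its norm is at most $\frac14+\frac12$. Hence $w=\sum_{n\ge0}L^n\delta_e$ lies in $\ell^2(G)$, is non-negative, and satisfies $w\ge Lw$. This gives (2.3). Since $w(e)\ge1$ and the $g_r$ exhaust $G$, the function $w$ is strictly positive. ∎

Given an admissible $w$, put $W(r,g)=4^{-r}w(g)$. This function is positive and tends to $0$ at infinity on $V$. So we can list the vertices as $v_1,v_2,\dots$ in non-increasing order of $W$. Assign each equation to the last vertex that it involves.

**Lemma 2.2.** *Fewer than $m$ equations are assigned to any vertex $v$. They prescribe the values of $x(v)$ at distinct points of $\Sigma$, in terms of the polynomials at earlier vertices. The value at $c$ is always one of them.*

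*Proof.* Let $v=(r,g)$. If $r\ge1$, then $W(0,gg_r)\ge3^{-r}w(g)>W(r,g)$. So each equation (C) or (Z) is assigned to the vertex on its left-hand side. This gives one equation at $v$, which uses the point $c$.

The equations (E) involving $v$ are of two kinds.

* For $r\ge1$, the equation using $x(v)(a_i)$ also involves $(r-1,gs_i)$. That vertex can precede $v$ only if $w(gs_i)\ge w(g)/4$. By (2.3), this holds for at most $k/10$ indices $i$.
* The equation using $x(v)(b_i)$ also involves $(r+1,gs_i^{-1})$. That vertex can precede $v$ only if $w(gs_i^{-1})\ge4w(g)$. This holds for at most $k/160$ indices $i$.

The total is at most $k/8+1<m$. ∎

By (2.1), we can therefore solve the equations one vertex at a time.

**Proposition 2.3.**

1. *The map $\Pi$ is onto, and $X\cong\mathbb T^{\mathbb N}$.*
2. *Let $w$ be admissible and $\Omega=\{W>\tau\}$, where $\tau>0$. Suppose a map $\Omega\to\mathcal P$ satisfies all equations (E), (C), (Z) that involve only vertices of $\Omega$. Then it extends to an element of $X$.*
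3. *The action $G\curvearrowright X$ is essentially free and mixing of all orders.*

*Proof.* (1) For each $v$, complete the points used by the equations assigned to $v$ to a set of $m$ points, by adding a nonempty set $J_v\subset\Sigma$. By (2.1) and induction along $v_1,v_2,\dots$, the continuous homomorphism
$$\widetilde X\to K^G\times\prod_{v}K^{J_v},\qquad x\mapsto\big(\Pi(x),\ (x(v)(t))_{v\in V,\ t\in J_v}\big)$$
is bijective. This proves (1).

(2) The set $\Omega$ is an initial segment of the list. Continue the same induction from there.

(3) Let $h\ne e$, and let $v$ be the later of $(0,e)$ and $(0,h)$. Since $J_v\neq\emptyset$, some $x\in X$ vanishes at all vertices before $v$ but not at $v$. Thus $h^{-1}x\ne x$. The fixed points of $h$ form a proper closed subgroup of the connected group $X$, so they have Haar measure zero.

For mixing, fix $n$, an admissible $w$, and a number $\tau>0$ that is not a value of $W$. Put
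$$\Omega=\{W>\tau\},\qquad \tau'=\max_{V\setminus\Omega}W<\tau,\qquad\Omega'=\{W>(\tau-\tau')/n\}.$$
The sets $\Omega\subset\Omega'$ are finite. Suppose $h_1,\dots,h_n\in G$ are such that all $h_i^{-1}h_j$, $i\ne j$, lie outside a sufficiently large finite set. Then the sets $h_i\Omega'$ are disjoint, and no equation involves vertices from two different sets $h_i\Omega$.

The function $w'=\sum_i w(h_i^{-1}\,\cdot\,)$ is admissible. Its associated function $W'=\sum_iW(h_i^{-1}\,\cdot\,)$ satisfies
$$\{W'>\tau\}=h_1\Omega\cup\dots\cup h_n\Omega.$$
Indeed, outside this union every summand is at most $\tau'$, and at most one summand exceeds $(\tau-\tau')/n$.

By (2) applied to $w'$, the restriction homomorphism $X\to\prod_i X|_{h_i\Omega}$ is onto. It therefore sends Haar measure to Haar measure, so the restrictions $x|_{h_i\Omega}$ are independent. Every finite subset of $V$ lies in such an $\Omega$. Mixing of all orders follows. ∎

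## 3. Expansion and rigidity

For $x\in\widetilde X$, put
$$N(x)=\max_{r\ge0}\ \varepsilon^r|x(r,e)|.$$
This is a continuous function. Put also $\delta=1/(2D)$.

**Proposition 3.1.** *If $x\ne0$, then $N(x)>0$. If $0<N(x)\le\delta$, then $N(s_i^{-1}x)\ge2N(x)$ for at least $3k/4$ indices $i$.*

*Proof.* Suppose $N(x)=0$. The equations (C) with $g=e$ and $r>m$ show that every coefficient of every $x(0,h)$ vanishes. By (E), (2.1) and induction on $r$, we get $x=0$.

Now suppose $0<N(x)\le\delta$. Since $|x(0,e)|\le1/(2D)$, there is $1\le r\le m$ with
$$\kappa|x(r,e)|\ge|x(r,e)(c)|=|\ell_r(x(0,e))|=D|x(0,e)|.$$
By the choice of $D$, this gives $\varepsilon^r|x(r,e)|\ge|x(0,e)|$. Hence the maximum defining $N(x)$ is attained at some $r\ge1$. Fix such an $r$.

By (E) and (2.2), at least $k-m=3k/4$ indices $i$ satisfy
$$\kappa|x(r-1,s_i)|\ge|x(r-1,s_i)(b_i)|=|x(r,e)(a_i)|\ge|x(r,e)|/\kappa.$$
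For these indices, $N(s_i^{-1}x)\ge\varepsilon^{r-1}\kappa^{-2}|x(r,e)|=2N(x)$. ∎

**Lemma 3.2.** *Let $\nu$ be a Borel probability measure on $\widetilde X$ with $|\nu(s_iB)-\nu(B)|\le\eta$ for all $i$ and all Borel sets $B$. Then*
$$\nu(\widetilde X\setminus\{0\})\le3\,\nu(N>\delta)+2\eta.$$

*Proof.* Put $u=\nu(\widetilde X\setminus\{0\})$ and $B_i=\{x:N(s_i^{-1}x)>N(x)\}$. The sets
$$s_i^{-1}B_i=\{y:N(y)>N(s_iy)\}\quad\text{and}\quad B_{\bar\imath}=\{y:N(s_iy)>N(y)\}$$
are disjoint and do not contain $0$. So $\nu(B_i)+\nu(B_{\bar\imath})\le u+\eta$. Averaging over $i$ and using Proposition 3.1, we get
$$\tfrac32\big(u-\nu(N>\delta)\big)\le\frac2k\sum_i\nu(B_i)\le u+\eta.$$
Rearranging gives the claim. ∎

**Proposition 3.3.** *Let $Z$ be $X$ or $\widetilde X$. The pair $(\widehat Z\rtimes\Gamma,\widehat Z)$ has relative property (T). For every $\Gamma$-invariant Borel probability measure $\mu$ on $Z$, the action $\Gamma\curvearrowright(Z,\mu)$ is rigid.*

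*Proof.* Let $\xi_n$ be asymptotically invariant unit vectors in unitary representations of $\widehat Z\rtimes\Gamma$. Let $\nu_n$ be the spectral measure of $\xi_n$ on $Z$.

The Fourier coefficients of $\nu_n$ tend to $1$. So $\nu_n$ tends weakly to the point mass at $0$, and $\nu_n(N>\delta)\to0$. Also $|\nu_n(s_iB)-\nu_n(B)|\le2\|s_i\xi_n-\xi_n\|$ for every Borel set $B$. Lemma 3.2 gives $\nu_n(\{0\})\to1$. Thus $\xi_n$ is at distance $o(1)$ from the $\widehat Z$-invariant vectors. This is relative property (T).

Let $M=L^\infty(Z,\mu)\rtimes\Gamma$. The characters and the canonical unitaries define a homomorphism $\widehat Z\rtimes\Gamma\to\mathcal U(M)$. Through it, the group acts by conjugation on every $M$-bimodule. Asymptotically central vectors are asymptotically invariant, so they are close to vectors that commute with all characters. The characters generate $L^\infty(Z,\mu)$, so the action is rigid. ∎

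**Proof of Theorem A.** Combine Propositions 2.3 and 3.3. ∎

**Proof of Theorem B.** Take $G=\Gamma$. Given $\Gamma\curvearrowright(Y,\eta)$, choose a Borel injection $j:Y\to K$. The map $y\mapsto(j(g^{-1}y))_g$ is an equivariant embedding into $K^\Gamma$. So we may assume that $Y=K^\Gamma$.

The fibres of $\Pi$ are cosets of $X$. Integrate their Haar measures against $\eta$ to obtain a $\Gamma$-invariant measure $\widetilde\eta$ on $\widetilde X$. The resulting action has $(Y,\eta)$ as a quotient, and it is rigid by Proposition 3.3.

In each fibre, the fixed set of $h\ne e$ is either empty or a coset of the null subgroup $\operatorname{Fix}_X(h)$. So the action is free.

The space $L^2(\widetilde\eta)\ominus L^2(\eta)$ is the closed span of the characters of $\widetilde X$ that are nontrivial on $X$. For two such characters, integration along the fibres gives $\langle h\chi,\chi'\rangle=0$ unless $(h\chi)|_X=\chi'|_X$. Since $\Gamma\curvearrowright X$ is mixing, this equality holds for only finitely many $h$. So the representation on $L^2(\widetilde\eta)\ominus L^2(\eta)$ is mixing, which proves the last assertion. ∎

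## 4. The actions of Theorem C

From now on, $G=\Gamma\times\Lambda$, and $G\curvearrowright(X,\mu)$ is given by Theorem A. Let $\mathcal R$ be the orbit relation of $\Gamma$ on $X$. It is ergodic and non-amenable. We discard $G$-invariant null sets without comment.

A *partial automorphism* of $\mathcal R$ is a nonsingular Borel bijection $\varphi:U\to U'$ between non-null sets that carries $\mathcal R|_U$ onto $\mathcal R|_{U'}$. By ergodicity, it scales $\mu$ by a constant. The elements of $G$ are examples.

Rigidity shows that there are essentially only countably many partial automorphisms. We will then choose a subrelation in general position with respect to all of them.

**Lemma 4.1.** *There are reflexive symmetric Borel graphs $\mathcal G_0\subset\mathcal G_1\subset\cdots$ on $X$, each of bounded degree, with the following properties. The graph of each $h\in G$ lies in some $\mathcal G_n$. For every partial automorphism $\varphi$, we have $(x,\varphi x)\in\bigcup_n\mathcal G_n$ for a.e. $x$ in its domain.*

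*Proof.* Let $\mathcal E$ be the set of partial automorphisms with domain $X$. Call $\psi,\psi'\in\mathcal E$ *equivalent* if $\psi'x\in\Gamma\psi x$ a.e. We first show that there are countably many classes.

Put $M_X=L^\infty(X)\rtimes\Gamma$ and $H=A\rtimes\Gamma\subset\mathcal U(M_X)$. Each $\psi\in\mathcal E$ induces an isomorphism $\Theta_\psi:M_X\to e_\psi M_Xe_\psi$, where $e_\psi=1_{\psi(X)}$. Give $\mathcal E$ the second countable topology of pointwise $\|\cdot\|_2$-convergence of $\Theta_\psi$ on $H$. It suffices to show that the classes are open.

The group $H$ acts unitarily on $e_\psi L^2(M_X)e_{\psi'}$ by $h\cdot\xi=\Theta_\psi(h)\xi\Theta_{\psi'}(h)^*$. We have
$$\|h\cdot(e_\psi e_{\psi'})-e_\psi e_{\psi'}\|_2\le\|\Theta_\psi(h)-\Theta_{\psi'}(h)\|_2.$$
Moreover, $\|e_\psi e_{\psi'}\|_2\to\|e_\psi\|_2>0$ as $\psi'\to\psi$. By relative property (T), there is a nonzero $A$-invariant vector $\xi$ whenever $\psi'$ is close enough to $\psi$.

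View $\xi$ as a function on $\mathcal R$. Almost every $(y,y')$ in its support satisfies $\chi(\psi^{-1}y)=\chi(\psi'^{-1}y')$ for all $\chi\in A$, and hence $\psi^{-1}y=\psi'^{-1}y'$. So the $\Gamma$-invariant set $\{x:\psi'x\in\Gamma\psi x\}$ is non-null, and therefore conull. Thus the classes are open.

Let $\psi_1,\psi_2,\dots$ represent the classes. Enumerate the maps $h$ and $h\psi_j$, for $h\in G$ and $j\geq1$. Let $\mathcal G_n$ be the reflexive symmetric graph given by the first $n$ of them.

Let $\varphi:U\to U'$ be a partial automorphism. Replacing it by its inverse, we may assume that its scaling constant is at most $1$. Cut $X$ into finitely many pieces, move each piece into $U$ by an element of the full pseudogroup of $\mathcal R$, and apply $\varphi$. The measures of the images add up to at most $1$, so further elements of the full pseudogroup make the images disjoint. This gives $\psi\in\mathcal E$ with $\varphi x\in\Gamma\psi x$ on $U$, and the lemma follows. ∎

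**Lemma 4.2.** *There are Borel subrelations $\mathcal S_0\subset\mathcal S_1\subset\cdots\subset\mathcal R$, where the classes of $\mathcal S_n$ have size $2^n$, whose union $\mathcal S$ satisfies*

$$(x,y),(x',y')\in\mathcal S,\quad(x,x'),(y,y')\in\mathcal G_n,\quad(x,x')\notin\mathcal S\quad\Longrightarrow\quad(x,y)\in\mathcal S_n.\tag{4.1}$$

*In particular, two distinct $\mathcal S$-classes are joined by only finitely many $\mathcal G_n$-edges.*

*Proof.* Let $\mathcal S_0$ be equality. Given $\mathcal S_n$, call two of its classes *adjacent* if a $\mathcal G_n$-edge joins them. This defines a reflexive graph of bounded degree on the standard Borel space $X/\mathcal S_n$. We look for a Borel matching of $\mathcal S_n$-classes within $\mathcal R$-classes such that every matched pair $\{C,C'\}$ satisfies:

* (a) no class is adjacent to both $C$ and $C'$;
* (b) there is no other matched pair $\{B,B'\}$ with $B$ adjacent to $C$ and $B'$ adjacent to $C'$.

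Consider the pairs within $\mathcal R$-classes that satisfy (a). Say that two pairs *conflict* if they intersect or together violate (b). Conflicts of the first kind admit a countable Borel colouring, by the Feldman–Moore theorem. Conflicts of the second kind form a graph of bounded degree, so they also admit one [KST]. Adding pairs greedily, one colour of the product colouring at a time, gives a maximal conflict-free Borel matching.

If $C$ is unmatched, conditions (a) and (b) exclude only finitely many unmatched partners for $C$. By maximality, each $\mathcal R$-class therefore contains only finitely many unmatched points. Since $\mathcal R$ is pmp with infinite classes, these points form a null set. Define $\mathcal S_{n+1}$ by merging the matched pairs.

To check (4.1), let $j$ be least such that both $(x,y)$ and $(x',y')$ lie in $\mathcal S_j$. Suppose $j>n$. By symmetry, we may assume that $x$ and $y$ lie in two different, matched $\mathcal S_{j-1}$-classes. If $(x',y')\in\mathcal S_{j-1}$, this contradicts (a). Otherwise the $\mathcal S_{j-1}$-classes of $x'$ and $y'$ form a matched pair. It is a different pair because $(x,x')\notin\mathcal S$, and this contradicts (b). ∎

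Write $[x]$ for the $\mathcal S$-class of $x$. Since $\mathcal S$ is hyperfinite and $\mathcal R$ is ergodic and non-amenable, almost every $\mathcal R$-class contains infinitely many $\mathcal S$-classes.

Let $I_x$ be the set of $\mathcal S$-classes in the orbit $Gx$. For a finite probability space $B$, let $\beta_x$ be the product measure on $B^{I_x}$. Define
$$Y_B=\{(x,\omega):x\in X,\ \omega\in B^{I_x}\},\qquad\nu=\int\beta_x\,d\mu(x),\qquad h(x,\omega)=(hx,\omega).$$
We view $Y_B$ as a Borel subset of $X\times B^G$ by recording the labels $\omega([hx])$, $h\in G$. This is a free pmp action of $G$. The projection $\pi(x,\omega)=x$ is equivariant and bijective on each orbit. For a function $f$ on $Y_B$ or a set $E\subset Y_B$, we write $f_x$ and $E_x$ for the fibres over $x$.

**Lemma 4.3.** *Let $\varphi:U\to U'$ be a partial automorphism of $\mathcal R$. Let $f\in L^\infty(\pi^{-1}U)$ satisfy $f_x=f_y$ whenever $(\varphi x,\varphi y)\in\mathcal S$. Then, for a.e. $x\in U$, the function $f_x$ depends at most on the label of $[\varphi x]$. In particular, it is constant if $\varphi x\notin Gx$.*

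*Proof.* Let $f_x=\sum_F f_{x,F}$ be the usual orthogonal decomposition on a product space. Here $F$ runs over the finite subsets of $I_x$, and $f_{x,F}$ depends only on the coordinates in $F$ and has mean zero in each of them. For $C\in I_x$, put
$$J_x(C)=\sum_{F\ni C}\|f_{x,F}\|_2^2/|F|.$$
Then $\sum_CJ_x(C)\le\|f_x\|_2^2$. We must show that $J_x(C)=0$ for $C\ne[\varphi x]$.

Suppose not. By Lemma 4.1, applied to the maps $h\varphi^{-1}$, there are $h\in G$, $n\in\mathbb N$, $\eta>0$ and a non-null set $E\subset U$ on which
$$J_x([hx])>\eta,\qquad[hx]\ne[\varphi x],\qquad(\varphi x,hx)\in\mathcal G_n.$$
Since $\mathcal S$ is pmp with infinite classes, there are distinct $x_1,x_2,\ldots\in E$ with all $\varphi x_j$ in one $\mathcal S$-class. The summable functions $J_{x_j}$ all coincide. So the classes $[hx_j]$ take only finitely many values. Hence infinitely many of the edges $(\varphi x_j,hx_j)$ join the same two distinct $\mathcal S$-classes. This contradicts Lemma 4.2. ∎

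It follows that **$\Gamma\curvearrowright Y_B$ is ergodic**. Indeed, if $f$ is $\Gamma$-invariant, apply the lemma with $\varphi=\gamma$ for each $\gamma\in\Gamma$. The classes $[\gamma x]$ are not all equal, so $f_x$ is constant. Ergodicity of $\mathcal R$ then shows that $f$ is constant.

For $0<p<1/2$, let $Y_p=Y_B$, where $B=\{0,1\}$ and the point $1$ has mass $p$. These are the actions of Theorem C.

**Noise.** Fix $p$ and $0<\rho<1$. Draw a bit that equals $1$ with probability $p$. Form a second bit by copying the first with probability $\rho$, and resampling it otherwise. Let $\widetilde B$ be $\{0,1\}^2$ with the resulting law, which is symmetric and has full support.

The two coordinates give trace-preserving embeddings
$$\iota_1,\iota_2:M_p\to\widetilde M=L^\infty(Y_{\widetilde B})\rtimes\Gamma.$$
Put $T_\rho=\iota_1^{-1}\circ E_{\iota_1(M_p)}\circ\iota_2$, where $E$ denotes the conditional expectation. This map is unital, trace-preserving and completely positive. It satisfies $T_\rho(bu_\gamma)=T_\rho(b)u_\gamma$ for $b\in L^\infty(Y_p)$, and it is the usual noise operator on each fibre. Hence $T_\rho\to\mathrm{id}$ pointwise in $\|\cdot\|_2$ as $\rho\to1$.

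The hypercontractivity theorem [O, Chapter 10] gives an exponent $1<s<2$, depending only on $p$ and $\rho$, such that $\|T_{\sqrt\rho}f\|_2\le\|f\|_s$ on each fibre. With $\sigma=2/s-1>0$, every Borel set $E\subset Y_p$ therefore satisfies

$$\langle T_\rho1_E,1_E\rangle\le\int\beta_x(E_x)^{1+\sigma}\,d\mu(x).\tag{4.2}$$

## 5. Stable orbit equivalences

**Proposition 5.1.** *Let $U\subset Y_p$ and $U'\subset Y_{p'}$ be non-null. Let $\theta:U\to U'$ be a nonsingular isomorphism of $\mathcal R_p|_U$ onto $\mathcal R_{p'}|_{U'}$. Then $p=p'$, and there is $\lambda\in\Lambda$ with $\theta(z)\in\Gamma\lambda z$ for a.e. $z\in U$.*

*Proof.* By ergodicity, $\theta$ scales the measure by a constant, and it is enough to prove the conclusion on a non-null subset of $U$. So we may shrink $U$ freely.

*Step 1: after shrinking $U$, the map $\theta$ lies over a map of $X$.*

By (R2), the inclusion $L^\infty(X)1_{U'}\subset1_{U'}M_{p'}1_{U'}$ is rigid. Transport it by $\theta$ into $1_UM_p1_U$, and apply (R1) to the maps $1_UT_\rho(\cdot)1_U$. We find $\rho<1$ such that
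$$\langle T_\rho b,b\rangle\ge\nu(U)/2$$
whenever $b=1_U\cdot(u\circ\pi\circ\theta)$ with $u:X\to\{\pm1\}$ Borel.

Take a finite Borel partition of $X$, and let $E_1,\dots,E_l\subset U$ be the preimages of its cells under $\pi\theta$. Give the cells independent random signs, average the last inequality, and use (4.2). This gives
$$\nu(U)/2\le\sum_j\langle T_\rho1_{E_j},1_{E_j}\rangle\le\int\max_j\beta_x((E_j)_x)^\sigma\,d\mu(x).$$

Now refine the partition so that the diameters of its cells tend to $0$. The maximum decreases to the mass of the largest atom of the image of $\beta_x|_{U_x}$ under $\omega\mapsto\pi\theta(x,\omega)$. So this image measure has an atom for a non-null set of $x$. Choose such an atom $\varphi(x)$ measurably. After shrinking $U$, we have $\pi\theta=\varphi\pi$ on $U$.

Apply the same argument to $\theta^{-1}$ and shrink again. We then also have $\pi\theta^{-1}=\varphi'\pi$ on $U'$, for some Borel map $\varphi'$. Put $U_0=\{x:\beta_x(U_x)>0\}$, and define $U_0'$ in the same way. Modulo null sets, $\varphi:U_0\to U_0'$ is a nonsingular bijection with inverse $\varphi'$.

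*Step 2: $\varphi$ is a partial automorphism of $\mathcal R$.*

Discard a null set, and let $x,x'\in U_0$ be $\mathcal R$-equivalent. If $U_x\cap U_{x'}$ is non-null, then $(\varphi x,\varphi x')\in\mathcal R$, because $\theta$ preserves orbits.

For the general case, note that $Y_p\times_XY_p=Y_{B\times B}$ is ergodic. So almost every pair of labellings of $I_x$ lies in $U_y\times U_y$ for some $y\in\Gamma x$. In particular, these sets cover $U_x\times U_{x'}$ up to a null set. Hence some $U_y$ meets both $U_x$ and $U_{x'}$ in non-null sets. Then $\varphi x$, $\varphi y$ and $\varphi x'$ are all $\mathcal R$-equivalent. The same argument applies to $\varphi'$.

*Step 3: $\theta$ preserves the labels.*

Extend $\theta$ to $\pi^{-1}U_0$ as follows. Given $z$, choose $z_1\in U\cap\Gamma z$, and let $\theta(z)$ be the unique point of $\Gamma\theta(z_1)$ above $\varphi(\pi z)$. By Step 2 and ergodicity, this defines an isomorphism between the relations restricted to $\pi^{-1}U_0$ and $\pi^{-1}U_0'$. It is piecewise of the form $\gamma'\theta\gamma$, so it scales the measure by a constant.

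Write $\theta(x,\omega)=(\varphi x,\omega')$. By uniqueness of disintegration, $\omega\mapsto\omega'$ is measure preserving for a.e. $x$. Since $\theta$ preserves orbits, $\omega'$ does not change when $x$ moves within $\Gamma x\cap U_0$.

Fix $h\in G$ and put $f_x(\omega)=\omega'([h\varphi x])$. This function takes values in $\{0,1\}$ and has mean $p'$. It satisfies the hypothesis of Lemma 4.3 for the partial automorphism $h\varphi$. Hence $\varphi x\in Gx$, and $f_x(\omega)$ is either $\omega([h\varphi x])$ or $1-\omega([h\varphi x])$. The second function has mean $1-p>1/2>p'$, so the first case holds. In particular, $p=p'$.

As $h$ was arbitrary, $\omega'=\omega$. Thus $\theta(z)\in Gz$ a.e., and $\theta$ agrees with a fixed element of $\Gamma\times\Lambda$ on a non-null subset of $U$. ∎

## 6. The factors

Write $M=M_p$ and $\mathcal A=L^\infty(Y_p)$. For a von Neumann subalgebra $P\subset M$, call a bounded sequence $(z_n)$ in $M$ *$P$-null* if $\|E_P(az_nb)\|_2\to0$ for all $a,b\in M$. A bounded sequence is $\mathcal A$-null exactly when each of its Fourier coefficients tends to $0$ in $\|\cdot\|_2$.

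We use two standard facts about Popa's intertwining relation $\prec$, for an abelian subalgebra $Q\subset M$.

* **(I1)** If $Q\prec P$, there are a projection $r\in P$, a normal unital homomorphism $\psi:Q\to rPr$ and a nonzero partial isometry $w\in Mr$ with $qw=w\psi(q)$ for all $q\in Q$. If $Q\not\prec P_j$ for each of countably many subalgebras $P_j$, then some sequence in $\mathcal U(Q)$ is $P_j$-null for all $j$. See [P2, Theorem 2.1 and Corollary 2.3] and [V, Remark 3.3].
* **(I2)** If $Q'\cap M$ is a Cartan subalgebra and $Q\prec\mathcal A$, then $Q'\cap M$ is unitarily conjugate to $\mathcal A$. See [P1, Theorem A.1], stated in this form in [PV2, Section 2].

For $\lambda\in\Lambda$, let $P_\lambda\subset M$ be the von Neumann algebra of the subrelation
$$\{((x,\omega),(y,\omega)):(\lambda x,\lambda y)\in\mathcal S\}\subset\mathcal R_p.$$
Put $P=P_e$. This algebra is hyperfinite. Each $P_\lambda$ is the image of $P$ under an automorphism of $M$ that preserves $\mathcal A$.

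A *cylinder function* is a bounded function that depends only on $x$ and on the labels of the classes $[hx]$, for $h$ in a finite subset of $G$.

**Lemma 6.1.**

1. *If $(z_n)$ is an $\mathcal A$-null sequence in $P$, then $\|E_P(y^*z_ny')\|_2\to0$ for all $y,y'\in M\ominus P$.*
2. *If $(z_n)$ is $P_\lambda$-null for all $\lambda$, then $\|E_{\iota_1(M)}(y^*\iota_1(z_n)y')\|_2\to0$ for all $y,y'\in\widetilde M\ominus\iota_1(M)$. The same holds for $\iota_2$.*

*Proof.* The sequences are bounded, so it suffices to treat $y,y'$ in a set whose span is $\|\cdot\|_2$-dense. Write $z_n=\sum_{g\in\Gamma}z_{n,g}u_g$.

(1) Take $y=bu_\gamma$ and $y'=b'u_{\gamma'}$, where $b,b'$ lie in the unit ball of $\mathcal A$ and $b$ is supported where $(x,\gamma^{-1}x)\notin\mathcal S$. The value of $z_{n,g}$ above $x$ contributes to $E_P(y^*z_ny')$ only if
$$(x,g^{-1}x)\in\mathcal S,\qquad(\gamma^{-1}x,\gamma'^{-1}g^{-1}x)\in\mathcal S,\qquad(x,\gamma^{-1}x)\notin\mathcal S.$$
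Choose $j$ such that $\mathcal G_j$ contains the graphs of $\gamma$ and $\gamma'$. By (4.1), any such $x$ lies in $F_g=\{x:(x,g^{-1}x)\in\mathcal S_j\}$. Hence
$$\|E_P(y^*z_ny')\|_2^2\le\sum_g\|z_{n,g}1_{F_g}\|_2^2.$$
We have $\sum_g\mu(F_g)=2^j$ and $\|z_{n,g}\|_\infty\le\|z_n\|$. So the right-hand side tends to $0$ by dominated convergence.

(2) Identify $M$ with $\iota_1(M)$. The unitaries $u_\gamma$ lie in $M$, so we may take $y=b$ and $y'=b'$ to be cylinder functions of norm at most $1$ with $E_{\mathcal A}(b)=E_{\mathcal A}(b')=0$. Let $F\subset G$ be a finite set that serves for both. Then
$$E_M(\bar bz_nb')=\sum_gz_{n,g}\,E_{\mathcal A}(\bar b\,u_gb'u_g^*)\,u_g.$$

Given $x$ and all the first labels, the second labels of distinct classes are independent. So $E_{\mathcal A}(\bar b\,u_gb'u_g^*)$ vanishes outside the union of the sets
$$Z_{g,h,h'}=\{x:(hx,h'g^{-1}x)\in\mathcal S\},\qquad h,h'\in F.$$
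Write $h=\gamma\lambda$ and $h'=\gamma'\lambda'$. The set $Z_{g,h,h'}$ is empty unless $\lambda=\lambda'$. In that case,
$$\sum_g\|z_{n,g}1_{Z_{g,h,h'}}\|_2^2=\|E_{P_\lambda}(u_\gamma z_nu_{\gamma'}^*)\|_2^2\to0.$$
Summing over $h,h'\in F$ proves the claim for $\iota_1$. The case of $\iota_2$ is symmetric. ∎

The next lemma is Popa's argument for controlling normalizers [P2, Section 3].

**Lemma 6.2.** *Let $N_0\subset N_1$ be tracial von Neumann algebras, $r\in N_0$ a projection, and $\psi:Q\to rN_0r$ a unital homomorphism. Suppose that $v_n\in\mathcal U(Q)$ satisfy $\|E_{N_0}(y^*\psi(v_n)y)\|_2\to0$ for all $y\in N_1\ominus N_0$. Let $\alpha\in\operatorname{Aut}(Q)$. If $y\in rN_1r$ satisfies $\psi(q)y=y\psi(\alpha(q))$ for all $q\in Q$, then $y\in N_0$.*

*Proof.* The element $y_0=y-E_{N_0}(y)$ satisfies the same relation. Hence
$$\|E_{N_0}(y_0^*y_0)\|_2=\|E_{N_0}(y_0^*y_0)\psi(\alpha(v_n))\|_2=\|E_{N_0}(y_0^*\psi(v_n)y_0)\|_2\to0.$$
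So $y_0=0$. ∎

**Proposition 6.3.** *Let $Q\subset M$ be abelian and rigid, and suppose that its normalizer generates $M$. Then $Q\prec\mathcal A$.*

*Proof.* Suppose that $Q\not\prec\mathcal A$.

*Step 1: $Q\not\prec P_\lambda$ for every $\lambda$.*

After applying an automorphism that preserves $\mathcal A$, it suffices to treat $P$. Suppose that $Q\prec P$, and take $r,\psi,w$ as in (I1). The element $d=E_P(w^*w)$ commutes with $\psi(Q)$. Cutting $\psi$ by the support of $d$, we may assume that this support is $r$.

Choose an $\mathcal A$-null sequence $v_n\in\mathcal U(Q)$. The sequence $\psi(v_n)d=E_P(w^*v_nw)$ is $\mathcal A$-null, because $E_P$ multiplies Fourier coefficients by indicator functions. Multiplying by $d^{-1}1_{[\eta,\infty)}(d)$ and letting $\eta\to0$, we see that $\psi(v_n)$ is $\mathcal A$-null.

If $u$ normalizes $Q$, then $y=w^*uw$ satisfies $\psi(q)y=y\psi(u^*qu)$. Lemmas 6.1(1) and 6.2 give $y\in P$. Hence $w^*Mw\subset P$. But $w^*Mw$ is a nonzero corner of the non-amenable factor $M$, while $P$ is hyperfinite. This is a contradiction.

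*Step 2: a corner of $\iota_2(M)$ can be conjugated into $\iota_1(M)$.*

By (R1), there is $\rho<1$ such that $\|T_\rho(v)-v\|_2\le1/2$ for all $v\in\mathcal U(Q)$. In the corresponding algebra $\widetilde M$, we get $\operatorname{Re}\tau(\iota_1(v)\iota_2(v)^*)\ge1/2$ for all such $v$.

The element of least $\|\cdot\|_2$-norm in the closed convex hull of these products is therefore nonzero. By its uniqueness, it intertwines $\iota_1|_Q$ and $\iota_2|_Q$. Its polar part is a nonzero partial isometry $w\in\widetilde M$ with
$$\iota_1(q)w=w\iota_2(q)\qquad(q\in Q).$$

By Step 1 and (I1), some sequence in $\mathcal U(Q)$ is $P_\lambda$-null for every $\lambda$. So Lemmas 6.1(2) and 6.2 apply to both $\iota_1$ and $\iota_2$. They give $w^*w\in\iota_2(M)$, and $w\iota_2(u)w^*\in\iota_1(M)$ for every $u$ that normalizes $Q$. Therefore
$$w\,\iota_2(M)\,w^*\subset\iota_1(M).\tag{6.1}$$
Since $M$ is a factor, we can multiply $w$ on the right by a unitary of $\iota_2(M)$ so that $w^*w\in\iota_2(\mathcal A)$. This preserves (6.1).

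*Step 3: a contradiction.*

Let the finite sets $F_n$ increase to $G$. Define unitaries $a_n\in\mathcal A$ by
$$a_n(x,\omega)=\prod_{C\in\{[hx]\,:\,h\in F_n\}}(-1)^{\omega(C)}.$$
The number $k_n(x)$ of factors tends to infinity a.e. By (6.1), and because $w^*w$ commutes with $\iota_2(a_n)$,
$$\|E_{\iota_1(M)}(w\iota_2(a_n)w^*)\|_2=\|w\|_2>0\qquad\text{for all }n.\tag{6.2}$$

Since $\widetilde B$ has full support, the conditional expectation of the sign of the second bit given the first has modulus at most some $c_0<1$. Let $b$ be a cylinder function on $Y_{\widetilde B}$ given by a finite set $F$. Conditional independence gives
$$|E_{\iota_1(\mathcal A)}(b\,\iota_2(a_n))|\le\|b\|_\infty\,c_0^{\,k_n(x)-|F|}\to0\quad\text{a.e.}$$
Approximate $y$ by sums of elements $u_\gamma b$, and $y'$ by sums of elements $b'u_{\gamma'}$, with $b,b'$ cylinder functions. We obtain $\|E_{\iota_1(M)}(y\iota_2(a_n)y')\|_2\to0$ for all $y,y'\in\widetilde M$. This contradicts (6.2). ∎

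**Proof of Theorem C.** Suppose that $M_p\cong M_{p'}^t$. Exchanging $p$ and $p'$ if necessary, we may assume that $t\le1$. Take a projection $e\in L^\infty(X)$ of trace $t$ and an isomorphism $\Theta:eM_{p'}e\to M_p$.

The algebra $Q=\Theta(L^\infty(X)e)$ is abelian, and it is rigid by Theorem A and (R2). Its normalizer generates $M_p$. Indeed, $eM_{p'}e$ is generated by the unitaries of $L^\infty(Y_{p'})e$ and by the full group of $\mathcal R$ restricted to the support of $e$, and all of these normalize $L^\infty(X)e$. Since $\Gamma\curvearrowright X$ is free,
$$Q'\cap M_p=\Theta(L^\infty(Y_{p'})e),$$
which is a Cartan subalgebra.

By Proposition 6.3 and (I2), after composing with an inner automorphism, $\Theta$ maps $L^\infty(Y_{p'})e$ onto $L^\infty(Y_p)$. The case $p=p'$, $e=1$ proves (3).

In general, $\Theta$ now induces an isomorphism of $\mathcal R_p$ onto the restriction of $\mathcal R_{p'}$ to a set of measure $t$. By Proposition 5.1, $p=p'$ and this isomorphism is given piecewise by elements of $G$. It therefore preserves the measure, so $t=1$. This proves (1).

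Finally, the action of $\Lambda$ on $Y_p$ gives a homomorphism $\Lambda\to\operatorname{Out}(\mathcal R_p)$. It is injective because $G$ acts freely, and surjective by Proposition 5.1. This proves (2). ∎
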